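\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Cycl}{\operatorname{Cycl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bbox}{\ \hfill\rule[-1mm]{2mm}{3.2mm}\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{\sc The Poincar\'e map and the cyclicity \\ of hyperbolic polycycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We study polycycles of smooth planar vector fields whose $k$ corners are hyperbolic saddles. We prove that such a polycycle has finite cyclicity with respect to arbitrary smooth perturbations if and only if its Poincar\'e map is not infinitely tangent to the identity, and we bound the cyclicity by a polynomial in the order $m$ of the tangency. Neither genericity nor an inverse integrating factor is assumed. When an analytic inverse integrating factor exists, $m$ is its vanishing multiplicity, and the cyclicity of a homoclinic loop is then always $2m$. If the $k$ saddles are weak and linearizable, the cyclicity is at least $2^km$. A polynomial example shows that finiteness fails when saddle--nodes are allowed.
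\end{abstract}

{\small\noindent 2020 {\it AMS Subject Classification:} 34C07, 34C37, 37G15.}

\section{Introduction and main results}

This paper deals with planar differential systems
\begin{equation}\label{sys}
\dot x=P(x,y),\qquad \dot y=Q(x,y),
\end{equation}
where $P$ and $Q$ are smooth, that is, of class $\mathcal C^\infty$. We write $\X=P\partial_x+Q\partial_y$ and $\omega=P\,dy-Q\,dx$.

A {\it polycycle} $\Gamma$ is a compact closed curve made of $k\ge1$ distinct singular points and $k$ regular orbits, its {\it sides}, which has a Poincar\'e return map $\Pi$. This map is defined on one half of a section $\Sigma$ transversal to a side, and we parameterize this half by a regular coordinate $\sigma>0$. The polycycle is {\it hyperbolic} if its singular points are hyperbolic saddles. The {\it ratio} of a saddle with eigenvalues $\lambda^-<0<\lambda^+$ is $r=-\lambda^-/\lambda^+$, and the saddle is {\it weak} if $r=1$.

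\begin{definition}
The cyclicity $\Cycl(\Gamma)$ is the supremum of the integers $M$ for which there are smooth fields $\X_n$, tending to $\X$ in the $\mathcal C^\infty$ topology near $\Gamma$, each with $M$ limit cycles which tend to $\Gamma$ in the Hausdorff metric.
\end{definition}

This is also the supremum of the cyclicities of $\Gamma$ in all smooth families. Indeed, a subsequence with $\|\X_n-\X\|_{\mathcal C^n}\le 2^{-2n^2}$ lies in the smooth family $\X+\sum_n\chi(2^n\lambda)(\X_n-\X)$, where $\chi$ is a bump function supported in $(3/4,3/2)$ with $\chi(1)=1$.

For an analytic system, an analytic {\it inverse integrating factor} is an analytic function $V$, not locally null, such that $\X V=V\operatorname{div}\X$. Equivalently, $\omega/V$ is closed where $V\ne0$. Its {\it vanishing multiplicity} on a regular orbit is the order of the zero of its restriction to a transversal section. Garc\'{\i}a, Giacomini and Grau \cite[Theorem 5]{GGG} considered a hyperbolic homoclinic loop ($k=1$) with $\Pi\neq{\rm id}$ and with such a factor of multiplicity $m$. Using the theorem of Roussarie \cite{Rou}, they found that the cyclicity is $2m-1$ if the $m$th saddle quantity is nonzero and $2m$ otherwise. Our purpose is to treat any number of saddles, and to do so without assuming that $V$ exists.

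For $k\ge2$, finite cyclicity is known in the following situations. Mourtada \cite{Mou91} proved it under generic conditions on the ratios. Degenerate polycycles with two saddles and a nontrivial return map are studied in \cite{Mou94,EM}. Ilyashenko and Yakovenko \cite{IY95} and Kaloshin \cite{Kal} bounded the cyclicity of elementary polycycles in generic families. The preprint \cite{Mou09} treats hyperbolic polycycles, including those with $\Pi={\rm id}$, inside a given finite--parameter analytic family. The recent preprints \cite{OAI} and \cite{Gul} give uniform bounds for polynomial fields of a given degree and for generic smooth families, respectively. In \cite{Mou09,OAI,Gul} the bound depends on the family or on the degree, so it does not control $\Cycl(\Gamma)$. The following theorem decides when $\Cycl(\Gamma)$ is finite.

\begin{theorem}\label{main}
Let $\Gamma$ be a hyperbolic polycycle of the smooth system {\rm(\ref{sys})} with $k$ saddles, and let $R\ge2$ be such that all the ratios lie in $(1/R,R)$.
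\begin{itemize}
\item[{\rm(a)}] If $m\ge1$ is an integer such that
\begin{equation}\label{order}
\limsup_{\sigma\to0^+}\,\sigma^{-m}\,|\Pi(\sigma)-\sigma|>0,
\end{equation}
then $\Cycl(\Gamma)\le C\,m^{e(k)}$, where $e(k)=(16k)^{k+2}$ and $C$ depends only on $k$ and $R$.
\item[{\rm(b)}] If there is no such $m$, then $\Cycl(\Gamma)=\infty$.
\end{itemize}
\end{theorem}

Ilyashenko \cite{Il} proved that the return map of a hyperbolic polycycle of an analytic system is the identity as soon as $\Pi(\sigma)-\sigma=O(\sigma^N)$ for all $N$. We therefore have the following consequence.

\begin{corollary}
A hyperbolic polycycle of an analytic system has finite cyclicity under smooth perturbations if and only if its return map is not the identity.
\end{corollary}

The general lower bounds that we know of are linear in the number of saddles: up to $k$ cycles in \cite{BGS}, and $k+1$ cycles in \cite{Duk} when the product of the ratios is $1$. The next result shows that the cyclicity can grow exponentially with $k$.

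\begin{theorem}\label{lower}
Let $\Gamma$ be a polycycle of the smooth system {\rm(\ref{sys})} with $k$ saddles, all of them weak and smoothly orbitally linearizable. If $\Pi(\sigma)-\sigma=O(\sigma^m)$ for an integer $m\ge1$, then $\Cycl(\Gamma)\ge 2^km$.
\end{theorem}

We now return to the setting of \cite{GGG}.

\begin{theorem}\label{iif}
Let $\Gamma$ be a hyperbolic polycycle of an analytic system {\rm(\ref{sys})} with $\Pi\ne{\rm id}$. Let $V$ be an analytic inverse integrating factor near $\Gamma$, with vanishing multiplicity $m$ on the side which meets $\Sigma$.
\begin{itemize}
\item[{\rm(a)}] We have $m\ge1$, the map $\Pi$ is analytic at $0$, and $\Pi(\sigma)-\sigma$ has a zero of order exactly $m$. Hence $\Cycl(\Gamma)\le Cm^{e(k)}$.
\item[{\rm(b)}] If $\Gamma$ is a homoclinic loop, then its saddle is weak and analytically orbitally linearizable, and $\Cycl(\Gamma)=2m$.
\end{itemize}
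Moreover, a hyperbolic homoclinic loop of an analytic system with $\Pi\neq{\rm id}$ has an analytic inverse integrating factor in a neighborhood if and only if $\Pi$ is the time--one map of a vector field $v(\sigma)\partial_\sigma$ which is analytic at $\sigma=0$.
\end{theorem}

Thus the alternative $2m-1$ of \cite{GGG} never occurs. The last statement addresses the existence problem raised in \cite{GGG}. It is the analogue for loops of a theorem of Enciso and Peralta-Salas on limit cycles \cite{EP}. The structural part of Theorem \ref{iif} is also close to the classification of Liouville--integrable saddle loops by Panazzolo, Resman and Teyssier \cite{PRT}.

The bound in Theorem \ref{main} must depend on each of $m$, $k$ and $R$, and the theorem is false for polycycles with saddle--nodes, even in the presence of a polynomial inverse integrating factor. On the other hand, we do not determine the exact cyclicity for $k\ge2$. The exponent $e(k)$ is not meant to be sharp, and we do not know whether the value $2^km$ in Theorem \ref{lower} is exact when $m$ is the order of $\Pi-{\rm id}$.

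Section \ref{proofs} contains the proofs, together with the auxiliary results on which they rest. Section \ref{examples} gives the examples which justify the first sentence of the previous paragraph.

\section{Auxiliary results and proofs}\label{proofs}

We use two standard facts. First, a $\mathcal C^\infty$--small perturbation inside a flow box can compose the transition map across the box with any prescribed map $\mathcal C^\infty$--close to the identity. Second, suppose that fields tending to $\X$ have polycycles or periodic orbits of cyclicity at least $M$ which tend to $\Gamma$. Then $\Cycl(\Gamma)\ge M$, by a diagonal argument.

\begin{lemma}\label{flat}
If the return map of a polycycle, hyperbolic or not, satisfies $\Pi(\sigma)-\sigma=o(\sigma^N)$, then its cyclicity is at least $N$.
\end{lemma}
{\it Proof.} Compose $\Pi$ with $\sigma\mapsto\sigma+\varepsilon\prod_{i=1}^N(\sigma-i\delta)$. For fixed $\varepsilon>0$ and small $\delta>0$, the new displacement has alternating signs at the points $(i+\frac12)\delta$, $0\le i\le N$. By Sard's theorem, after adding a small constant it has at least $N$ simple zeros between them. Let $\delta$ and $\varepsilon$ tend to $0$. \bbox

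This proves Theorem \ref{main}(b). The main step for part (a) is to show that the displacement of a perturbed field is bounded below, in a local sup norm, by a fixed power of the distance to the edge of its domain. There are at most $k$ critical scales, which we call walls. Khovanskii's theorem carries the lower bound across a wall, and a convexity inequality carries it from one wall to the next.

We begin with two lemmas of function theory. A holomorphic function is called {\it $\kappa$--valent} if it is constant or takes each value at most $\kappa$ times, counted with multiplicity. For a fixed $\ell>0$ and real $s$ we put
\[
\|g\|_s=\max_{[s,s+\ell]}|g|.
\]
The first lemma is a form of the classical length--area principle; see \cite{Hay}, and \cite{RY} for the relation between valency and growth.

\begin{lemma}\label{minmod}
Let $g$ be holomorphic and $\kappa$--valent, $\kappa\ge1$, near the disc $|z-z_0|\le\rho$, and let $g_0$ be the maximum of $|g|$ on $|z-z_0|\le3\rho/4$. Then $|g|\ge e^{-140\kappa}g_0$ on some circle with center $z_0$ and radius in $(3\rho/4,\rho)$.

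Consequently, if $g$ is $\kappa$--valent near the closed $2\ell$--neighborhood of $[s,s+\ell]$ and $|s'-s|\le\ell$, then $\|g\|_{s'}\ge e^{-140\kappa}\|g\|_s$.
\end{lemma}
{\it Proof.} We may assume that $g$ is not constant. Put $\Lambda=140\kappa$, and let $W$ be the part of the disc where $e^{-\Lambda}g_0<|g|<g_0$. By the maximum principle, each circle $C_u$ of radius $u\in(3\rho/4,\rho)$ has a point where $|g|\ge g_0$. If the statement fails, it also has a point where $|g|<e^{-\Lambda}g_0$. Hence
\[
\Lambda^2\le\Big(\int_{C_u\cap W}|g'/g|\,|dz|\Big)^2\le2\pi u\int_{C_u\cap W}|g'/g|^2\,|dz|.
\]
Dividing by $2\pi u$, integrating in $u$ and using the valency, we get
\[
\frac{\Lambda^2}{2\pi}\log\frac43\le\iint_W|g'/g|^2\le2\pi\kappa\Lambda.
\]
Thus $\Lambda<138\kappa$, a contradiction.

For the second statement, let $z_0\in[s,s+\ell]$ be a point where $\|g\|_s$ is attained, and let $\rho\le2\ell$ be the largest distance from $z_0$ to a point of $[s',s'+\ell]$. Every circle with center $z_0$ and radius in $(3\rho/4,\rho)$ meets this interval. \bbox

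An {\it exponential polynomial of order $\mu$} will mean a solution of a linear homogeneous equation of order $\mu$ with constant coefficients whose characteristic roots all lie in the real interval $[-\mu,\mu]$. Sums and products of such functions are again of this type, and their orders are bounded in terms of the given ones. The following inequality is of Tur\'an type.

\begin{lemma}\label{convex}
There is $K_0=K_0(\mu,\ell)$ such that every exponential polynomial $E$ of order $\mu$ satisfies, for $a<b\le s$ and $\theta=(b-a)/(s-a)$,
\[
\|E\|_b\le K_0\,(1+b-a)^\mu\,\|E\|_a^{1-\theta}\,\|E\|_s^{\theta}.
\]
\end{lemma}
{\it Proof.} The vector $J=(E,E',\dots,E^{(\mu-1)})$ satisfies $J'=AJ$, where the companion matrix $A$ ranges over a compact set. By compactness, $|J(t)|$ and $\|E\|_t$ are comparable, with constants depending only on $\mu$ and $\ell$. In a unitary basis, $A$ is the sum of a real diagonal matrix and a bounded strictly triangular one. Solving the triangular system gives $\|e^{iyA}\|\le K_1(1+|y|)^{\mu}$ for real $y$, with $K_1=K_1(\mu)$. So $|J(t+iy)|\le K_1(1+|y|)^\mu|J(t)|$. It remains to apply the three lines theorem to the components of $J(z)/(z-a+1)^\mu$ in the strip $a\le\Re z\le s$. \bbox

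We also need the following two known results.

\begin{theorem}{\sc\cite{IY91}}\label{nf}
Let a smooth family $\X_\lambda$ have a hyperbolic saddle at $\lambda=0$, and let $K$ be an integer. For small $\lambda$, there is a $\mathcal C^K$ family of local charts in which $\X_\lambda$ is a positive multiple of
\begin{equation}\label{normal}
x\partial_x-y\Big(r+\sum_{i=1}^d a_i\,(x^py^q)^i\Big)\partial_y ,
\end{equation}
with $r$ and $a_i$ continuous in $\lambda$. Here $r(0)=p/q$ if $r(0)$ is rational, and the sum is absent otherwise.
\end{theorem}

\begin{theorem}{\sc\cite[\S1.4]{Kho}}\label{kho}
Consider $n$ equations in $z\in\mathbb R^n$. Assume that they are polynomials of degree at most $d$ in $z$, in $u$ exponentials $e^{\langle a_i,z\rangle}$, and in $u$ pairs $\sin\langle b_i,z\rangle$, $\cos\langle b_i,z\rangle$. Then the number of nondegenerate solutions with all $|\langle b_i,z\rangle|<\pi/2$ is at most $2^{2u^2}d^n(nd+u+1)^{2u}$.
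\end{theorem}

From now until the end of the proof of Theorem \ref{main}, we assume (\ref{order}). We fix an integer $M\ge1$ and fields $\X_n=\X_{\lambda_n}$, $\lambda_n\to0$, of a smooth family through $\X$, each with $M$ limit cycles tending to $\Gamma$. We must bound $M$.

The index $n$ is mostly omitted and is always taken large. The letters $C$ and $C_0$ denote constants which depend only on $k$ and $R$. The constants implicit in $O(\cdot)$ and $\asymp$ may depend on the family, on $M$ and on auxiliary parameters, but not on $n$. The same holds for the threshold $T$ used below.

We first reduce the problem to a holomorphic function. Choose $K>\max\{M,(m+1)R^k+1\}$ and apply Theorem \ref{nf} at each saddle, numbering first the saddle at which the side through $\Sigma$ ends. After reflections and a rescaling, each chart contains the unit square and the corner of $\Gamma$ is the first quadrant. Let $D_j$ be the Dulac map from $\{y=1\}$ to $\{x=1\}$ at the $j$th saddle. Let $f_j$ be the increasing $\mathcal C^K$ transition map from there to the next saddle. The $M$ cycles are fixed points of
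\begin{equation}\label{chain}
f_k\circ D_k\circ\dots\circ f_1\circ D_1 .
\end{equation}
Condition (\ref{order}) holds in this coordinate, because it is invariant under $\mathcal C^1$ conjugacy.

We now replace each $f_j$ by its Lagrange interpolation polynomial at $K$ nodes tending to $0$, among which are the $M$ points of the cycles. (Interpolation is used in cyclicity problems in \cite{Kal}.) The $M$ fixed points are preserved. The divided differences converge, so the new $f_j$ tends to the Taylor polynomial of degree $K-1$ of the unperturbed transition map.

Let $\Pi_\infty$ be the limit of the new map (\ref{chain}). The Dulac maps satisfy $xD'(x)/D(x)=O(1)$, by (\ref{Dprime}) below, and the argument of each $f_j$ is $O(\sigma^{1/R^k})$. Therefore $\Pi_\infty/\Pi=1+O(\sigma^{(K-1)/R^k})$, and $\Pi_\infty$ also satisfies (\ref{order}).

The small values $x_1>0$ for which the points $x_{j+1}=f_j(D_j(x_j))$, $j<k$, are all positive form an interval. Let $c_1\ge0$ be its left end, and put $c_{j+1}=f_j(D_j(c_j))$ for $j\le k$, where $D_j(0)=0$. Then $c_1,\dots,c_k\ge0$. All the $c_j$ tend to $0$ as $n\to\infty$, since the cycles tend to $\Gamma$. Define
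\[
U_j(\xi)=f_j(D_j(c_j+\xi))-c_{j+1},\qquad \xi_1=e^{-t},\qquad \xi_{j+1}=U_j(\xi_j),
\]
\[
G(t)=c_{k+1}-c_1+\xi_{k+1}-\xi_1 .
\]
Thus $G$ is the displacement of (\ref{chain}) at the point $c_1+e^{-t}$. It has $M$ real zeros which tend to $+\infty$ as $n\to\infty$. For each large fixed $t$ we have
\begin{equation}\label{limit}
G(t)\to\Pi_\infty(e^{-t})-e^{-t}\qquad(n\to\infty).
\end{equation}

We next describe a single corner, and drop the index $j$. If $r(0)$ is irrational then $D(x)=x^r$, and the sum in (\ref{dulac}) below is empty. Otherwise put $\alpha=p-qr$, so that $|\alpha|\le1/4$ for large $n$. Let $\Omega(s)=\int_0^se^{\alpha u}du$ be the \'Ecalle--Roussarie compensator. The orbit of (\ref{normal}) through $(x,1)$ is $(xe^s,e^{-rs}Y(s))$, where
\[
Y'=-Y\sum_i a_i\,(ve^{\alpha s}Y^q)^i,\qquad Y(0)=1,\qquad v=x^p.
\]
We regard $v$ as an independent parameter and write $Y=1+\sum_{i\ge1}Y_iv^i$. With $\Omega$ as independent variable the equation reads
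\[
\frac{dY}{d\Omega}=-vY^{q+1}\sum_i a_i\,\big(v(1+\alpha\Omega)Y^q\big)^{i-1}.
\]
By induction, each $Y_i$ is a polynomial in $\Omega$ of degree at most $i$, whose coefficients are bounded as $n\to\infty$.

Let $x$ be small with $|\arg x|<\pi/2$, put $\tau=-\log x$, and let $|v|\le|x|^{1/2}$. On the segment $[0,\tau]$ we have $|ve^{\alpha s}|\le|x|^{1/4}$, so the solution exists there and $|Y-1|\le1/2$. Cauchy's estimate in $v$ gives
\begin{equation}\label{dulac}
D(x)=x^r\Big(1+\sum_{i\ge1}Y_i(\Omega(\tau))\,x^{pi}\Big),\qquad |Y_i(\Omega(\tau))\,x^{pi}|\le|x|^{pi/2}.
\end{equation}
In particular $D$ is holomorphic in this sector, and for $|\arg x|\le\pi/4$
\begin{equation}\label{Dprime}
D'(x)=r\,x^{r-1}\big(1+O(|x|^{1/2})\big).
\end{equation}
We write $U=\varphi\circ A$, where
\[
A(\xi)=D(c+\xi)-D(c)=\xi\int_0^1D'(c+s\xi)\,ds,\qquad \varphi(a)=f(D(c)+a)-f(D(c)).
\]
The polynomial $\varphi$ has bounded degree and bounded coefficients, with $\varphi(0)=0$ and $\varphi'(0)\asymp1$.

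Let $|\arg\xi|\le\vartheta\le1/(2R)$. The argument of the integrand is at most $(R-1)\vartheta+o(1)$ in absolute value as $c,\xi\to0$, so there is no cancellation in the integral. Hence, for small $c$ and $\xi$,
\begin{equation}\label{U}
\begin{gathered}
|U(\xi)|\asymp|A(\xi)|\asymp|\xi|\,(c+|\xi|)^{r-1},\qquad |\xi|^R\le|U(\xi)|\le|\xi|^{1/R},\\
\xi U'(\xi)/U(\xi)=O(1),\qquad|\arg U(\xi)|\le R\vartheta+o(1).
\end{gathered}
\end{equation}

We now fix $h=(2R)^{-k}$ and $\ell=h/3$, and put $H=\{\Re t>T-1,\ |\Im t|<h\}$. For large $T$ and $t\in H$, it follows from (\ref{U}) that
\[
|\arg\xi_j|\le(2R)^{j-1}h,\qquad|\xi_j|\le e^{-\Re t/R^k}.
\]
So $G$ is holomorphic in $H$, and $|G|\le1$ there.

\begin{lemma}\label{approx}
There is $C_0\ge1$ with the following property. For each $\nu\ge1$ and $T$ large, there is a function $G_\nu$, holomorphic and $C_0\nu^{16k}$--valent in $H$, such that $|G-G_\nu|\le e^{-\nu\Re t}$.
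\end{lemma}
{\it Proof.} Let $N=\lceil R^{k+1}(\nu+1)+R^2\rceil$. At each corner, let $\tilde D$ be obtained by keeping in (\ref{dulac}) the terms with $pi<2N$. Then $D-\tilde D=O(|x|^N)$, and $\tilde D$ is a polynomial of degree at most $4N$ in $x$, $x^r$ and $\Omega$.

If $c>0$, let $S(\xi)$ be the Taylor polynomial of degree $N-1$ of $(D-\tilde D)(c+\xi)$ at $\xi=0$. If $c=0$, let $S=0$. Put
\[
\tilde A(\xi)=\tilde D(c+\xi)+S(\xi)-D(c).
\]
Then $A-\tilde A=O(|\xi|^N)$ for $|\arg\xi|\le1/4$. For $|\xi|\le c/4$ this is Cauchy's estimate in the disc $|\xi|\le c/2$. For $|\xi|\ge c/4$ it holds because the coefficient of $\xi^i$ in $S$ is $O(c^{N-i})$.

Let $\tilde\varphi$ be the truncation of $\varphi$ at degree $N-1$, and let $\tilde U=\tilde\varphi\circ\tilde A$. By (\ref{U}),
\[
\tilde U/U=1+O(|\xi|^{N/R-R}).
\]
Define $\tilde\xi_j$ and $G_\nu$ in the same way as $\xi_j$ and $G$, with $\tilde U_j$ in place of $U_j$. Since $\xi U'/U=O(1)$, induction on $j$ gives $\tilde\xi_j/\xi_j=1+O(e^{-(\nu+1)\Re t})$, with $\tilde\xi_j$ in the same sector as $\xi_j$. This proves the error bound.

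To bound the valency, put $z_j=\log(c_j+\tilde\xi_j)$ for $1\le j\le k$, so that $|\Im z_j|\le1/(2R)$. We have $\tilde U_j(\tilde\xi_j)=P_j(z_j)$, where $P_j$ is a polynomial of degree at most $4N^2$ in $z_j$, $e^{z_j}$, $e^{r_jz_j}$ and $e^{-\alpha_jz_j}$. A root of $G_\nu(t)=w$ gives a solution of
\[
e^{z_{j+1}}=c_{j+1}+P_j(z_j)\quad(j<k),\qquad c_{k+1}+P_k(z_k)-e^{z_1}=w .
\]
Distinct roots give distinct values of $z_1$. The first $k-1$ equations define a smooth curve with local parameter $z_1$, so simple roots give nondegenerate solutions.

Take real and imaginary parts and apply Theorem \ref{kho} with $2k$ unknowns, $u=3k$ and $d=8N^2$. There are at most $CN^{16k}$ simple roots. If $G_\nu$ is not constant, a small change of $w$ splits multiple roots into simple ones, so the same bound holds with multiplicities. Finally, $N\le C\nu$. \bbox

This approximation lets us extend a lower bound over a short interval, regardless of the position of the $c_j$.

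\begin{lemma}\label{short}
For $\nu\ge1$ put $\kappa=C_0(3\nu)^{16k}$ and $\varepsilon(\nu)=\ell\nu/(280\kappa)<1/2$. Let $T$ be large and $s\ge T$. If $\|G\|_s\ge e^{-\nu s}$, then $\|G\|_{s'}\ge e^{-2\nu s'}$ for $s\le s'\le(1+\varepsilon(\nu))s$.
\end{lemma}
{\it Proof.} We have $\|G_{3\nu}\|_s\ge\frac12e^{-\nu s}$. Applying Lemma \ref{minmod} at most $\varepsilon(\nu)s/\ell+1$ times, we obtain
\[
\|G_{3\nu}\|_{s'}\ge\tfrac12e^{-140\kappa}e^{-3\nu s/2}\ge2e^{-2\nu s'}.
\]
The error between $G$ and $G_{3\nu}$ is at most $e^{-3\nu s'}$. \bbox

We now define the walls. For real $t$ put $w_j=-\log\xi_j$, and let $\gamma_j=-\log c_j\in(0,\infty]$. Define functions on $[0,\infty)$ by
\[
L_1(t)=t,\qquad L_{j+1}=L_j+(r_j-1)\min\{L_j,\gamma_j\}.
\]
They are continuous and piecewise affine, with $L_j(0)=0$ and slopes in $[R^{-k},R^k]$. By (\ref{U}), $w_j=L_j+O(1)$ for $t\ge T$.

A {\it wall} is a point $t$ such that $L_j(t)=\gamma_j$ for some $j\le k$. There are at most $k$ walls, and they depend on $n$. An interval $I\subset[T,\infty)$ is {\it $\eta$--free} if each $t\in I$ is at distance at least $\eta t$ from all walls. On such an interval every $L_j$ is affine, and for each $j\le k$ one of the quotients $\xi_j/c_j$, $c_j/\xi_j$ is $O(e^{-\eta t/R^k})$ throughout $I$.

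\begin{lemma}\label{expand}
Fix $\eta>0$ and let $T$ be large. For every $N$ there is $\mu$, independent of $n$ and of the $\eta$--free interval $I$, such that $|G-E|\le\mu e^{-Nt}$ on $I$ for some exponential polynomial $E$ of order $\mu$.
\end{lemma}
{\it Proof.} All estimates in this proof are uniform in $n$ and $I$. Call a function {\it expandable} if it is $O(e^{bt})$ for some $b$ and has the approximation property of the statement. Call it {\it small} if, in addition, it is $O(e^{-\delta t})$ for some $\delta>0$.

Expandable functions form a ring. Let $g$ be small and let $\Phi$ be holomorphic and uniformly bounded on a fixed disc around $0$. Taylor's formula shows that $\Phi(g)-\Phi(0)$ is small.

Let $\Lambda$ be affine, with bounded slope and with $\Lambda=O(t)$ on $I$, and let $g$ be small. Then $e^{b(\Lambda+g)}$ is expandable for bounded real $b$. So is
\[
\Omega(\Lambda+g)=\Omega(\Lambda)+e^{\alpha\Lambda}\Omega(g),
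\]
because $\Omega(\Lambda)$ solves the equation $y''=\alpha\Lambda'y'$.

We claim that on $I$
\begin{equation}\label{claim}
w_j=L_j+\mbox{(bounded constant)}+\mbox{(small function)}.
\end{equation}
This is clear for $j=1$. Assume it for some $j\le k$, and drop the index.

Suppose first that $\xi/c$ is the exponentially small quotient. Then $\xi/c=e^{\gamma-w}$ is small. We have
\[
A(\xi)=D'(c)\,\xi\,\Phi(\xi/c),\qquad\Phi(z)=\frac1{D'(c)}\int_0^1D'(c+scz)\,ds .
\]
By (\ref{Dprime}), $\Phi$ is uniformly bounded on $|z|<1/2$ and $D'(c)\asymp c^{r-1}$. Also $\Phi(0)=1$. So $-\log A$ is the sum of $w+(r-1)\gamma$, a bounded constant and a small function.

Suppose now that $c/\xi$ is the exponentially small quotient, which includes the case $c=0$. Then $c/\xi$ is small, and $\tau=-\log(c+\xi)$ differs from $w$ by a small function. Each term of the sum in (\ref{dulac}), at $x=c+\xi$, is therefore expandable. Since $\tau\ge t/R^k-O(1)$, the bound in (\ref{dulac}) shows that the whole sum is small. If $c>0$, the function $D(c)/\xi^r=(D(c)/c^r)\,e^{r(w-\gamma)}$ is also small. Hence $A/\xi^r-1$ is small, and so is $-\log A-rw$.

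In both cases $-\log A$ is the sum of $L_{j+1}$, a bounded constant and a small function. In particular $A$ is small, and then so is $\varphi(A)/(\varphi'(0)A)-1$. This proves (\ref{claim}) for $j+1$. It follows that $G=c_{k+1}-c_1+e^{-w_{k+1}}-e^{-t}$ is expandable. \bbox

The essential feature of the next lemma is that the exponent in its conclusion depends neither on $\eta$ nor on the length of the interval.

\begin{lemma}\label{long}
Fix $\nu\ge1$ and $\varepsilon,\eta\in(0,1)$, and let $T$ be large. Suppose that $[a,s+\ell]$ is $\eta$--free, that $(1+\varepsilon)a\le b\le\min\{2a,s\}$, and that $\|G\|_b\ge e^{-\nu b}$. Then $\|G\|_s\ge e^{-4\nu s/\varepsilon}$.
\end{lemma}
{\it Proof.} Take $E$ from Lemma \ref{expand} with $N=4\nu/\varepsilon+1$. Then $\|E\|_a\le2$ and $\|E\|_b\ge\frac12e^{-2\nu a}$. Since $a\ge T$ is large, Lemma \ref{convex} gives
\[
\|E\|_s^\theta\ge\frac{e^{-2\nu a}}{4K_0(1+a)^\mu}\ge e^{-3\nu a},\qquad\theta=\frac{b-a}{s-a}\ge\frac{\varepsilon a}{s}.
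\]
Thus $\|E\|_s\ge e^{-3\nu s/\varepsilon}$, and the error $\mu e^{-Ns}$ is absorbed. \bbox

We can now establish the lower bound at all scales.

\begin{proposition}\label{loj}
There are $B\le Cm^{(16k)^{k+1}}$ and $T$ such that, for all large $n$, we have $\|G\|_s\ge e^{-Bs}$ for every $s\ge T$.
\end{proposition}
{\it Proof.} Put
\[
\nu_0=m+1,\qquad\varepsilon_i=\varepsilon(\nu_i),\qquad\varepsilon_i'=\frac{\varepsilon_i}{12(k+1)},\qquad\nu_{i+1}=\frac{8\nu_i}{\varepsilon_i'}.
\]
Then $2\nu_i\le\nu_{i+1}\le C\nu_i^{16k}$, so $B=\nu_{k+1}$ has the required size. Let $\eta_i=\frac14\min\{\varepsilon_i',\varepsilon_{i+1}\}$.

Choose $T$ so large that Lemmas \ref{short} and \ref{long} hold for these finitely many parameters. Since $\Pi_\infty$ satisfies (\ref{order}), we can also require that $|\Pi_\infty(e^{-T})-e^{-T}|>e^{-\nu_0T}$. By (\ref{limit}), $\|G\|_T\ge e^{-\nu_0T}$ for large $n$.

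For each such $n$ we construct $T=s_0\le s_1\le\dots\le\infty$ with two properties:
\begin{itemize}
\item[(i)] $\|G\|_s\ge e^{-\nu_is}$ for all finite $s\in[T,s_i]$;
\item[(ii)] if $s_i<\infty$, then at least $i$ walls lie in $(0,(1+\varepsilon_i/2)s_i]$.
\end{itemize}
Both hold for $i=0$. Suppose that they hold for $i$ and that $s_i<\infty$. By Lemma \ref{short}, $\|G\|_s\ge e^{-2\nu_is}$ for $T\le s\le(1+\varepsilon_i)s_i$.

The interval $\big((1+\varepsilon_i/2)s_i,(1+\varepsilon_i)s_i\big)$ contains an open subinterval without walls whose length is at least $\varepsilon_is_i/(2k+2)$. Let $a<b$ be the points which divide this subinterval into three equal parts. Then $(1+\varepsilon_i')a\le b\le2a$. Let $t^*$ be the first wall to the right of $b$, with $t^*=\infty$ if there is none, and put
\[
s_{i+1}=\max\Big\{b,\ \frac{t^*}{1+\varepsilon_{i+1}/2}\Big\}.
\]
The walls to the left of $b$ are at most $(1-\varepsilon_i')a$, and $t^*\ge(1+2\eta_i)s_{i+1}$. Hence $[a,s+\ell]$ is $\eta_i$--free for every finite $s\in[b,s_{i+1}]$, as $T$ is large. Lemma \ref{long}, with the parameters $2\nu_i$, $\varepsilon_i'$ and $\eta_i$, gives (i) for $i+1$. If $t^*$ is finite, then
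\[
(1+\varepsilon_i/2)s_i<t^*\le(1+\varepsilon_{i+1}/2)s_{i+1},
\]
which gives (ii) for $i+1$.

There are at most $k$ walls, so $s_i=\infty$ for some $i\le k+1$. \bbox

{\it Proof of Theorem} \ref{main}. Only (a) remains to be proved. Let $g=G_{B+1}$ be given by Lemma \ref{approx}. It is $\kappa$--valent with $\kappa=C_0(B+1)^{16k}\le Cm^{e(k)}$.

Let $t_0$ be one of the $M$ zeros of $G$. It is as large as we please when $n$ is large, so Proposition \ref{loj} gives $\|g\|_{t_0}\ge\frac12e^{-Bt_0}$. By Lemma \ref{minmod} with $\rho=2\ell$, there is a circle centered at $t_0$, of radius less than $2\ell$, on which
\[
|g|\ge\tfrac12e^{-140\kappa}e^{-Bt_0}>e^{-(B+1)(t_0-2\ell)}\ge|G-g| .
\]
The boundary of the union of the $M$ corresponding discs is contained in these circles. By Rouch\'e's theorem, $G$ and $g$ have the same number of zeros in this union. Therefore $M\le\kappa$. \bbox

We turn to the lower bound. It rests on the fact that steering an orbit past a weak saddle can double the number of terms that we control in a transition map. Near a weak, smoothly orbitally linearizable saddle, the field is a positive multiple of $x\partial_x-y\partial_y$ in a chart which we may assume to contain $[-3,3]^2$. We use $u=xy$ as coordinate on the transversal sections, so that the passage from $\{y=2\}$ to $\{x=2\}$ is the identity.

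\begin{lemma}\label{double}
Let $N\ge1$, and let $g$ be a smooth germ with $g'(0)>0$ and $g(u)=u+O(u^N)$. There are arbitrarily $\mathcal C^\infty$--small perturbations, supported in the chart, for which the passage from $\{y=2\}$ to $\{x=2\}$ is smooth near $u=0$ and equals $g(u)+O(u^{2N})$. The orbit with $u=0$ avoids the saddle and is arbitrarily close to the two separatrices.
\end{lemma}
{\it Proof.} Using a cut--off function supported in $(-2,2)^2$, we change the field in the unit square to a multiple of $x\partial_x-y(1+\sum_{i=1}^Na_iu^{i-1})\partial_y$, with small $a_i$. The Dulac map $D(u)$ from $\{y=1\}$ to $\{x=1\}$ is then obtained by following $\dot u=-\sum a_iu^i$ from $u$ during the time $-\log u$. We claim that the $a_i$ can be chosen as functions of $\delta$ so that, as $\delta\to0^+$,
\begin{equation}\label{jets}
a_i\to0,\qquad D^{(i)}(\delta)\to g^{(i)}(0)\quad(0\le i\le2N-1).
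\end{equation}
For $N=1$ we have $D(u)=u^{1+a_1}$, and $a_1=\log g'(0)/\log\delta$ will do.

For $N\ge2$, put $a_i=b_i\delta^{N-i}/\log\delta$ and $S(z)=\sum_{i=1}^N b_iz^i$. Then $D(\delta z)/\delta$ is the image of $z$ under the flow of $S\partial_z$ at time $\delta^{N-1}(1+\log z/\log\delta)$. Hence
\[
D(\delta z)=\delta z+\delta^N\Big(1+\frac{\log z}{\log\delta}\Big)S(z)+O(\delta^{2N-1}),
\]
uniformly for bounded $b=(b_i)$ and for $z$ in a complex neighborhood of $1$. This gives (\ref{jets}) for $i<N$. It also gives
\[
D^{(N)}(\delta)=N!\,b_N+o(1),\qquad
\delta^{i-N}(\log\delta)\,D^{(i)}(\delta)=(S\log z)^{(i)}(1)+o(1)\quad(N<i<2N).
\]
The linear map $\mathcal L:\mathbb R^N\to\mathbb R^N$ given by the leading terms on the right is invertible. Indeed, let $\mathcal Lb=0$. Then $b_N=0$, and $z^N(S\log z)^{(N+1)}=\sum_{i=1}^{N-1}d_ib_iz^{i-1}$ with constants $d_i\ne0$. This polynomial has degree at most $N-2$ and a zero of order $N-1$ at $z=1$, so $b=0$.

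The equations $D^{(i)}(\delta)=g^{(i)}(0)$, $N\le i<2N$, thus take the form $\mathcal Lb=(g^{(N)}(0),0,\dots,0)+o(1)$. The error is continuous in $b$ and uniform on bounded sets. Brouwer's theorem gives a bounded solution, which proves (\ref{jets}).

Let $\psi$ be the polynomial of degree less than $2N$ such that $\psi(D(\delta+u))=g(u)+O(u^{2N})$. By (\ref{jets}), $\psi$ tends to the identity. The regular transitions from $\{y=2\}$ to $\{y=1\}$ and from $\{x=1\}$ to $\{x=2\}$ also tend to the identity. Small perturbations in flow boxes turn them into $u\mapsto u+\delta$ and $\psi$, respectively. \bbox

{\it Proof of Theorem} \ref{lower}. In linearizing charts all the corner maps are the identity. So $\Pi$ is a smooth diffeomorphism up to $\sigma=0$, and its order of contact with the identity does not depend on the section. Apply Lemma \ref{double} at one of the saddles, with $N=m$ and $g=\Pi^{-1}$. We obtain an arbitrarily close field with a polycycle arbitrarily close to $\Gamma$. This polycycle has $k-1$ weak linearizable saddles, and its return map is $u+O(u^{2m})$.

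After $k$ such steps we have a periodic orbit with return map $u+O(u^{2^km})$. A small perturbation makes its multiplicity exactly $2^km$, and a further one splits it into $2^km$ hyperbolic limit cycles. \bbox

{\it Proof of Theorem} \ref{iif}. Take $\Sigma$ and $\sigma$ analytic. The restriction of $\omega/V$ to $\Sigma$ is $d\sigma/v(\sigma)$, where $v$ is analytic and has order $m$ at $0$. Since $\omega/V$ is closed and vanishes along the orbits, we have $v(\Pi(\sigma))=v(\sigma)\Pi'(\sigma)$ for small $\sigma>0$; this is the identity of \cite[Theorem 2]{GGG}. Hence
\[
\int_\sigma^{\Pi(\sigma)}\frac{ds}{v(s)}=\tau
\]
is constant, and $\tau\ne0$ because $\Pi\ne{\rm id}$. Letting $\sigma\to0$ shows that $v(0)=0$. Thus $m\ge1$ and $\Pi$ is the time--one map of $\tau v(\sigma)\partial_\sigma$. In particular $\Pi$ is an analytic diffeomorphism at $0$, and $\Pi-{\rm id}$ has order exactly $m$. Together with Theorem \ref{main}, this proves (a).

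Let now $\Gamma$ be a loop for which $\Pi$ is an analytic diffeomorphism at $0$. Then so is the Dulac map, because the regular transition is one. This forces $r=1$. If some saddle quantity were nonzero, then in a chart (\ref{normal}) with $K$ large the Dulac map would be $x+cx^j\log x+o(x^j\log x)$, with $c\ne0$ and $j<K$. Such a map is not of class $\mathcal C^K$ at $0$. So the saddle is formally orbitally linearizable, and by Brjuno's theorem \cite{Br} it is analytically orbitally linearizable.

Roussarie's theorem \cite{Rou} states that, if all saddle quantities vanish and $\Pi-{\rm id}$ has order $m$, then at most $2m$ limit cycles bifurcate from the loop in any smooth family. Theorem \ref{lower} gives the opposite inequality. This proves (b).

In the last statement, necessity has just been shown. Conversely, let $\Pi$ be the time--one map of an analytic field $v\partial_\sigma$. As above, the saddle is weak and analytically orbitally linearizable. So it has a local analytic first integral $u$ with $du=\zeta\omega$, where $\zeta$ does not vanish. Move $\Sigma$ close to the saddle and take $u$ as its coordinate. Continue $u$ and $\zeta$ along the homoclinic orbit. After one turn, the two determinations of $u$ differ by $\Pi$; by analyticity this holds on both sides of the orbit. Since $\Pi$ preserves $du/v(u)$, the function $V=v(u)/\zeta$ is single--valued and analytic near $\Gamma$. The form $\omega/V=du/v(u)$ is closed, so $V$ is an inverse integrating factor. \bbox

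\section{Examples}\label{examples}

We give three polynomial examples, each with a polynomial inverse integrating factor. The first realizes the hypotheses of Theorem \ref{lower}. The second shows that the constant in Theorem \ref{main} has to depend on the ratios, and the third that hyperbolicity cannot be dropped. We write $\rho^2=x^2+y^2$, and $\theta$ denotes the polar angle.

\medskip
{\bf Example 1.} Let $\Gamma$ be the boundary of a convex polygon with $k\ge3$ sides and with the origin in its interior. Let $l_1,\dots,l_k$ be affine functions, positive in the interior, which vanish on the sides. Put $F=l_1\cdots l_k$. For $m\ge1$, consider
\[
\dot x=-\rho^2F_y+xF^m,\qquad\dot y=\rho^2F_x+yF^m .
\]
With $V=\rho^2F^m$ we have $\omega/V=d\theta-dF/F^m$, so $V$ is an inverse integrating factor of multiplicity $m$ on each side. Near each vertex there is an analytic first integral with a Morse saddle point, namely
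\[
Fe^{-\theta}\quad(m=1),\qquad F\big(1+(m-1)\theta F^{m-1}\big)^{-1/(m-1)}\quad(m\ge2).
\]
So $\Gamma$ is a polycycle with weak linearizable saddles. The form $\omega/V$ has period $2\pi$ just inside $\Gamma$, whence $\Pi\ne{\rm id}$. Theorems \ref{lower} and \ref{iif} give
\[
2^km\le\Cycl(\Gamma)\le Cm^{e(k)} .
\]
For $m=1$ the return map is hyperbolic, and still at least $2^k$ limit cycles bifurcate.

\medskip
{\bf Example 2.} Let the polygon be a triangle and let $N\ge1$ be an integer. Define a polynomial system by $\omega=V\,dH/H$, where
\[
H=l_1\,l_2\,l_3^N e^{\theta},\qquad V=\rho^2\,l_1l_2l_3 .
\]
Then $\Gamma$ is a hyperbolic polycycle with ratios $1$, $N$ and $1/N$. The return map multiplies a branch of $H$ by a constant $\beta=e^{\pm2\pi}$, so (\ref{order}) holds with $m=1$.

The vertex $l_1=l_2=0$ is a weak linearizable saddle, at which we may take $u$ to be a constant multiple of $H$. Apply Lemma \ref{double} there, to first order, with $g(u)=u/\beta$. We obtain arbitrarily close fields having a polycycle, arbitrarily close to $\Gamma$, which passes through the other two vertices only. Its return map is $H\mapsto H+O(H^2)$.

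On a section transversal to the side $l_3=0$, with coordinate $\sigma=l_3$, this return map is $\sigma+O(\sigma^{N+1})$. By Lemma \ref{flat}, $\Cycl(\Gamma)\ge N$. Hence no bound depending only on $k$ and $m$ exists, already for $k=3$ and $m=1$.

\medskip
{\bf Example 3.} In the previous example, take instead
\[
H=l_1\,l_2\,e^{-1/l_3}e^{\theta},\qquad V=\rho^2\,l_1l_2l_3^2 .
\]
This defines a polynomial system of degree $5$. At each end of the side $l_3=0$ there are analytic coordinates in which $H=Xe^{-1/Z}$ and the triangle is the quadrant $X,Z>0$. So these two vertices are saddle--nodes, and the triangle occupies a hyperbolic sector of each. The return map again multiplies $H$ by $e^{\pm2\pi}$. In the coordinate $\sigma=l_3$ it is
\[
\Pi(\sigma)=\sigma\pm2\pi\sigma^2+O(\sigma^3),
\]
so (\ref{order}) holds with $m=2$.

The perturbation used in Example 2 produces polycycles through the two saddle--nodes with return map $H\mapsto H+O(H^2)$. In the coordinate $\sigma$ this map is $\sigma+O(e^{-1/\sigma})$. By Lemma \ref{flat} these polycycles have infinite cyclicity, and therefore $\Cycl(\Gamma)=\infty$.

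\end{document}
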